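\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dem}{\operatorname{dem}}
\newcommand{\opt}{\operatorname{opt}}

\title{Computing the Cycle of Minimum Cost-to-Time Ratio\\ in Almost-Linear Strongly Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the task of finding a cycle of minimum cost-to-time ratio in a directed graph with $n$ vertices, $m$ edges, and real costs and transit times. We give a deterministic strongly polynomial algorithm with running time $m^{1+o(1)}$. This improves on the $\tilde O(m^{3/4}n^{3/2})$ algorithm of Bringmann, Hansen, and Krinninger [ICALP'17] and is optimal up to a subpolynomial factor. It also improves on Karp's $O(mn)$ bound for the minimum mean cycle, and it detects negative cycles under real weights in almost-linear time without randomization. The main tool is a dynamic data structure that approximately minimizes the weighted $\ell_1$-norm of the reduced edge weights, for all values of a parameter at once and regardless of the size of the numbers.
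\end{abstract}

\section{Introduction}

In the minimum ratio cycle problem, every edge $e$ of a directed graph has a cost $c(e)$ and a transit time $t(e)$, and we look for a cycle $C$ that minimizes $c(C)/t(C)$. The optimum is the best long-run cost per unit of time in the system that the graph describes, which is why the problem occurs in performance analysis and quantitative verification. Unit transit times give the minimum mean cycle problem, which in turn contains negative cycle detection.

For integer inputs with few bits, binary search solves the problem in near-linear time. Strongly polynomial algorithms, whose number of arithmetic operations depends only on the size of the graph, have been much slower. Bringmann, Hansen, and Krinninger~\cite{BHK17} obtained a running time of $\tilde O(m^{3/4}n^{3/2})$ and asked whether $\tilde O(mn)$ is possible.\footnote{The notation $\tilde O(\cdot)$ suppresses polylogarithmic factors. We assume that the input has no isolated vertices.} That would nearly match Karp's $O(mn)$ bound for the minimum mean cycle~\cite{Kar78}.

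\subparagraph{Our results.}
We give a deterministic strongly polynomial algorithm that finds a minimum ratio cycle in time $m^{1+o(1)}$ (Theorem~\ref{thm:main} in Section~\ref{sec:main}). The same bound follows for the minimum mean cycle and for negative cycle detection with real weights (Corollary~\ref{cor:mean}).

We do not use parametric search. Instead, every edge gets a positive slack, initially $1$, and we change the slacks in ways that never increase their sum along an optimal cycle. An edge whose slack exceeds $n$ can thus be discarded. A barrier function shows that $m^{1+o(1)}$ small changes suffice until all remaining cycles are optimal.

Most of the work goes into finding each change quickly. This is a dynamic $\ell_1$-regression problem whose optimum can drop by an arbitrarily large factor when a single edge is discarded. We show that after setting aside $k\,m^{o(1)}$ edges, only a quasipolynomial range of values matters for the next $k$ updates (Theorem~\ref{thm:fit} in Section~\ref{sec:fit}). Within this range we can use flow algorithms for small integers, and we handle the edges set aside recursively (Section~\ref{sec:ds}).

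\subparagraph{Prior Work.}
The problem goes back to Dantzig, Blattner, and Rao~\cite{DBR67} and to Lawler (see~\cite{Law76}). The following strongly polynomial bounds are known for general graphs:
\begin{itemize}
\item $\tilde O(n^3)$, by Megiddo's parametric search~\cite{Meg83};
\item $\tilde O(m^{3/4}n^{3/2})$ and $n^3/2^{\Omega(\sqrt{\log n})}$, by parametric search over other parallel shortest path algorithms~\cite{BHK17}.
\end{itemize}
Karczmarz and Sankowski~\cite{KS21} obtained $\tilde O(n^{7/6})$ for planar graphs. Karczmarz, Nadara, and Soko{\l}owski~\cite{KNS25} gave an incremental algorithm and list the bounds of~\cite{BHK17} as the best static ones.

A line of work started by Fineman~\cite{Fin24} recently led Hair, Li, Li, and Zhang~\cite{HLLZ26a} to a randomized $m^{1+o(1)}$ algorithm for shortest paths with negative real weights. Using it as the sequential test in~\cite{BHK17}, with hop parameter $n^{1/3}$, immediately gives a randomized $\tilde O(mn)$ algorithm for the minimum ratio cycle. We therefore regard $\tilde O(mn)$ as the bound to beat. Parametric search pays for a sequential test in every parallel round, and the known strongly polynomial parallel algorithms with almost-linear work need polynomially many rounds even for nonnegative weights~\cite{KNS25,HLLZ26b}.

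Among weakly polynomial algorithms, Lawler's binary search combined with negative cycle detection for integer weights~\cite{BNW22,HJS25} takes time $m\cdot\operatorname{polylog}(nW)$ if all numbers are bounded by $W$.

We build on several earlier ideas. Steps measured in a weighted $\ell_1$-norm come from the flow algorithm of Chen et al.~\cite{CKL22}. Closest to our method is the dual version of van den Brand et al.~\cite{BCK24}, which updates slacks along the cuts of a dynamic tree cut sparsifier and requires polynomially bounded integer costs. Discarding a variable once it is certified to vanish in every $0/1$ solution is the source of strong polynomiality in Chubanov's algorithm~\cite{Chb12}. Recursing on the part of a tree spanned by few terminals follows the core graph technique of~\cite{Mad10,CKL22}. Other sources are named where we use them.

\section{Preliminaries}

We count arithmetic operations and comparisons on reals at unit cost. All algorithms below are deterministic. The letter $m$ always refers to the input graph. We fix an integer $d\ge1$, on which all $O(\cdot)$ and $o(\cdot)$ terms may depend, and aim for time $m^{1+1/d+o(1)}$.

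A number is \emph{short} if it equals $i2^{-j}$ for integers $|i|\le m^{O(1)}$ and $0\le j\le O(\log m)$. A real of magnitude $m^{O(1)}$ can be rounded to a short number, with any inverse polynomial error, by $O(\log m)$ comparisons.

\subsection{Potentials and Networks}

We assume as usual that the input graph $G$ has a cycle and that every cycle has positive transit time. Cycles are directed and simple. Let $\lambda^*$ be the minimum ratio. For a \emph{potential} $p\colon V\to\R$ and an edge $e=(v,v')$ we write $\nabla p(e)=p(v')-p(v)$. A vector of the form $\nabla p$ is a \emph{tension}; it sums to zero along every cycle. The weights $c-\lambda^*t$ have no negative cycle, so shortest path distances give the following standard fact.

\begin{lemma}[see \cite{Law76}]\label{lem:witness}
There is a potential $p$ with $c-\lambda^*t+\nabla p\ge0$.
\end{lemma}

\begin{definition}
A \emph{network} $N$ is a directed multigraph, possibly with loops, in which every edge $e$ has a short \emph{capacity} $u_e>0$, a real \emph{gradient} $g_e$, and a \emph{weight} $z_e$, which is an affine function of $\lambda$. We define
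\[
\|y\|=\sum_e u_e|y_e|,\qquad Y_N(\lambda)=\{z(\lambda)+\nabla p \mid p\in\R^V\},\qquad \nu_N(\lambda)=\min_{y\in Y_N(\lambda)}\|y\|.
\]
An \emph{update} inserts or deletes an edge. The data of an edge do not change while it is present.
\end{definition}

We write $\|y\|_H$ for the norm taken over the edges of $H$. If $\pi$ assigns an affine function to every vertex, then replacing $z$ by the \emph{reduced weights} $z+\nabla\pi$ does not change $Y_N(\lambda)$. Paths, cuts, and connectivity in a network ignore edge directions. In the weight of a walk, an edge traversed backwards counts negatively.

\subsection{Regression with Small Numbers}

\begin{theorem}[\cite{BCK23,BCK24}]\label{thm:regression}
Let $H$ be a graph with at most $M\le m^{O(1)}$ edges and short capacities. Let $w\in\R^{E(H)}$ have entries of magnitude $m^{O(1)}$, and let $\opt=\min_p\|w+\nabla p\|$.
\begin{enumerate}
\item[(a)] A potential $p$ with short values and $\|w+\nabla p\|\le\opt+1/4$ can be computed in time $Mm^{o(1)}$.
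\item[(b)] Let $M\ge m^{\Omega(1)}$ and let $H$ undergo edge deletions. In total time $Mm^{o(1)}$ we can run a \emph{monitor} that raises an alarm whenever $\opt<1/8$, and only if $\opt\le1/4$.
\end{enumerate}
\end{theorem}

Indeed, by linear programming duality, $\opt$ is the maximum of $\langle w,f\rangle$ over circulations with $|f_e|\le u_e$. After rounding $w$ and scaling, this is a minimum cost flow problem with polynomially bounded integer data. Part~(a) follows from the almost-linear flow algorithm of~\cite{BCK23}, with optimal potentials obtained as distances in the residual graph~\cite{HJS25}. Part~(b) is the decremental thresholded minimum cost flow algorithm of~\cite{BCK24}.

\subsection{Tree Cut Sparsifiers}

\begin{theorem}[\cite{BCK24}]\label{thm:treecut}
Let $H$ be a graph with $M$ edges and polynomially bounded capacities that undergoes $O(M)$ edge insertions and deletions. In total time $M^{1+o(1)}$ one can maintain a capacitated tree $T_0$ with $V(H)\subseteq V(T_0)$ such that, for all disjoint $S,S'\subseteq V(H)$,
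\[
\operatorname{mincut}_H(S,S')\le\operatorname{mincut}_{T_0}(S,S')\le M^{o(1)}\operatorname{mincut}_H(S,S').
\]
\end{theorem}

We need a version of small depth. In a rooted tree we identify each non-root node $x$ with the edge from its parent to $x$. We write $S_x$ for the set of vertices of $H$ in the subtree of $x$.

\begin{lemma}\label{lem:tree}
Let $H$ have $2M$ vertices, at most $M=m^{\Theta(1)}$ edges, and short capacities. Under $U$ updates, we can maintain in time $(M+U)m^{o(1)}$ a tree $T$ with $V(H)\subseteq V(T)$, a fixed root, depth $h=O(\log m)$, and short capacities $u_x\ge0$ such that
\begin{enumerate}
\item[(T1)] the edges of $H$ with exactly one end in $S_x$ have total capacity at most $u_x$;
\item[(T2)] every potential $p$ on $V(H)$ has an extension $\bar p$ to $V(T)$ with $\|\nabla\bar p\|_T\le m^{o(1)}\|\nabla p\|_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Join a new root to all vertices by edges of sufficiently small inverse polynomial capacity. Apply Theorem~\ref{thm:treecut} to this graph, restarting after every $M$ updates. Maintain a top tree~\cite{AHLT05} of $T_0$ with the root exposed. This is a binary hierarchy of height $O(\log m)$ of subtrees, called clusters, each with one or two boundary nodes. A change of $T_0$ changes $O(\log m)$ clusters.

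Going bottom-up, we contract a cluster with one boundary node to that node, and a cluster with two boundary nodes to an edge of least capacity on the path between them. When a node $x$ becomes an inner node of a cluster, it has one or two edges in the contracted tree. We contract the one of larger capacity and make its other end the parent of $x$ in $T$. We let $u_x$ be the total capacity of these one or two edges. This takes constant time per cluster and gives depth $O(\log m)$.

By construction, $u_x$ is the capacity in $T_0$ of the cut around the descendants of $x$, which gives (T1). The path in $T_0$ from $x$ to its parent lies in the cluster, and its capacities are at least $u_x/2$. Every edge of $T_0$ lies in $O(\log m)$ clusters. So every cut of $T$ exceeds the same cut of $T_0$ by a factor of at most $O(\log m)$.

Set $u_x=0$ if $u_x$ is below the least possible capacity of an edge of $H$. Cap the other capacities at a bound on the total capacity of $H$, and round them up to powers of two. This preserves (T1). It also cancels the effect of the edges at the root: every $S\subseteq V(H)$ can now be separated from $V(H)\setminus S$ in $T$ at $m^{o(1)}$ times its cut capacity in $H$, even if that capacity is zero. For (T2), take for every threshold $\tau$ the inclusion-minimal minimum cut of $T$ that separates $\{p>\tau\}$ from the rest of $V(H)$. These sets are nested by submodularity, so they are the level sets of an extension $\bar p$. Integrating over $\tau$ gives the bound.
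\end{proof}

\subsection{Expanders}

\begin{theorem}[\cite{LS21}]\label{thm:decomp}
Consider a graph with at most $M\le m^{O(1)}$ vertices and edges, and integer demands $0\le\dem(v)\le m^{O(1)}$. In time $Mm^{o(1)}$ one can partition the vertices into parts with at most $\dem(V)/8$ edges between different parts such that, for some $\phi=m^{-o(1)}$, every part $X$ and every $S\subseteq X$ satisfy
$|E(S,X\setminus S)|\ge\phi\min\{\dem(S),\dem(X\setminus S)\}$.
\end{theorem}

The next lemma is a standard form of expander routing (cf.~\cite{Chu23}).

\begin{lemma}\label{lem:routing}
Consider a graph with $M\le m^{O(1)}$ edges and conductance at least $\phi=m^{-o(1)}$, and a list of vertex pairs in which each $v$ occurs at most $m^{o(1)}\deg(v)$ times. In time $Mm^{o(1)}$ one can connect all pairs by paths of length $m^{o(1)}$ such that every edge is used $m^{o(1)}$ times.
\end{lemma}

\begin{proof}
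Route the $P$ pairs in turn with a decremental structure for $m^{o(1)}$-approximate all-pairs shortest paths, which has almost-linear total update time~\cite{BPS21,Chu21}. Skip a pair if its distance estimate exceeds $\Lambda$, and delete an edge once it has been used $K$ times. At most $P\Lambda/K$ edges are deleted. By expander pruning~\cite{SW19}, all vertices outside a set of volume $O(P\Lambda/(K\phi))$ stay within distance $O(\phi^{-1}\log m)$ of each other. For suitable $\Lambda,K=m^{o(1)}$, at most half of the pairs are therefore skipped. Repeat $O(\log m)$ times on the skipped pairs.
\end{proof}

\section{Almost-Linear Time Algorithm for General Graphs}\label{sec:main}

\subsection{A Data Structure for Improving Directions}

The algorithm uses the following data structure, which we construct in Sections~\ref{sec:fit} and~\ref{sec:ds}. It offers a set of directions, executes moves along them implicitly, and reports their effect on an edge before that effect becomes large.

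\begin{theorem}\label{thm:ds}
There is an integer $\alpha=m^{o(1)}$ such that, for any $\epsilon=m^{-o(1)}$, the following can be maintained for an initially empty network $N$ with at most $m$ edges under updates.

The structure implicitly holds vectors $y_1,y_2\in\R^{E(N)}$ and a finite set $\cF$ of tensions, all of norm at most~$1$. It explicitly holds their inner products with $g$ and two affine functions $\zeta_1,\zeta_2$. For every $\lambda$:
\begin{enumerate}
\item[(D1)] $\zeta_1(\lambda)y_1+\zeta_2(\lambda)y_2\in Y_N(\lambda)$.
\item[(D2)] Every $y\in Y_N(\lambda)$ can be written as $\zeta_1(\lambda)y_1+\zeta_2(\lambda)y_2+\sum_{f\in\cF}\gamma_ff$ with
\[
|\zeta_1(\lambda)|+|\zeta_2(\lambda)|+\sum_{f\in\cF}|\gamma_f|\le\alpha\|y\|.
\]
\end{enumerate}
It also holds an implicit \emph{backlog} $b\in\R^{E(N)}$. For $y\in\{y_1,y_2\}\cup\cF$ and $|\xi|\le1$, a \emph{push} of $\xi y$ adds $\xi y$ to $b$. During any operation the structure may \emph{release} an amount $\delta$ on an edge $e$, that is, output $(e,\delta)$ and subtract $\delta$ from $b_e$.
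\begin{enumerate}
\item[(D3)] Between operations, $u_e|b_e|\le\epsilon$ for all $e$. The backlog of an edge starts at zero and is released completely when the edge is deleted. The sum of $u_e|\delta|$ over all releases is at most the sum of $|\xi|$ over all pushes.
\end{enumerate}
Any sequence of $m^{1+o(1)}$ updates and pushes takes time $m^{1+1/d+o(1)}$.
\end{theorem}

\subsection{Finding an Optimal Cycle}

\begin{theorem}\label{thm:main}
A deterministic strongly polynomial algorithm finds a minimum ratio cycle in a directed graph with real costs and transit times in time $m^{1+o(1)}$.
\end{theorem}

Let $\kappa=1/\alpha$, $\epsilon=\kappa/40$, and $\omega(s)=1/s+1/s^2$. The network $N$ consists of the \emph{live} edges of $G$, with weights $z_e(\lambda)=c(e)-\lambda t(e)$. The \emph{slack} $s_e$ of a live edge is $1$ plus the sum of the $e$-entries of all vectors pushed so far. We write $\bar s_e$ for the slack at the last insertion of $e$. At that insertion, $u_e=g_e$ is set to a short number between $\omega(\bar s_e)$ and $(1+\epsilon)\omega(\bar s_e)$.

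The algorithm computes the ratio $\bar\lambda$ of an arbitrary cycle, inserts all edges, and then repeats the following steps.
\begin{enumerate}
\item\label{st:cut} If some $f\in\cF$ has $|\langle g,f\rangle|\ge\kappa$, push $\pm\epsilon f$ with the sign of $\langle g,f\rangle$, and go to Step~\ref{st:refresh}.
\item\label{st:lambda} Let $L(\lambda)=|\zeta_1(\lambda)|+|\zeta_2(\lambda)|$. Find the largest $\lambda'\le\bar\lambda$ with
\begin{equation}\label{eq:good}
\zeta_1(\lambda')\langle g,y_1\rangle+\zeta_2(\lambda')\langle g,y_2\rangle\ge\kappa L(\lambda').
\end{equation}
\item\label{st:push} If $L(\lambda')=0$, output any cycle of live edges and stop. Otherwise push $\epsilon\,\zeta_j(\lambda')y_j/L(\lambda')$ for $j=1,2$.
\item\label{st:refresh} While the amounts released on some edge $e$ since its last insertion sum to at least $\epsilon/u_e$ in absolute value, delete $e$. This reveals $s_e$. Insert $e$ again if $s_e\le n$, and discard it otherwise.
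\end{enumerate}

\subsubsection{Correctness}

We first show that Step~\ref{st:lambda} never underestimates the optimum.

\begin{lemma}\label{lem:lambda}
In Step~\ref{st:lambda}, the number $\lambda'$ exists and satisfies $\lambda'\ge\lambda^*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:witness} there is a nonnegative $\sigma\in Y_N(\lambda^*)$. Decompose it as in (D2). Since $g=u$ and Step~\ref{st:cut} did not apply,
\[
\kappa L(\lambda^*)+\kappa\sum_f|\gamma_f|\le\|\sigma\|=\langle g,\sigma\rangle\le\sum_{j=1}^2\zeta_j(\lambda^*)\langle g,y_j\rangle+\kappa\sum_f|\gamma_f|.
\]
So $\lambda^*$ satisfies~\eqref{eq:good}. The solutions of~\eqref{eq:good} form a closed set, and $\lambda^*\le\bar\lambda$.
\end{proof}

\begin{lemma}\label{lem:barrier}
The slacks of live edges stay between $1/\Psi_0$ and $2n$, where $\Psi_0=m(1+\ln(2n))$. The algorithm stops after $O(\alpha^2\Psi_0)$ iterations.
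\end{lemma}

\begin{proof}
Consider the barrier
\[
\Psi=\sum_{e\text{ live}}\Big(\frac1{s_e}+\ln\frac{2n}{s_e}\Big).
\]
It starts at $\Psi_0$, and its partial derivatives are $-\omega(s_e)$. We argue by induction over the iterations. The total vector $y$ pushed in one iteration satisfies $\|y\|\le\epsilon$ and $\langle g,y\rangle\ge\kappa\epsilon$.

At the start of the iteration, $u_e|s_e-\bar s_e|\le2\epsilon$ by (D3) and Step~\ref{st:refresh}. Since $u_e\ge1/\bar s_e$, every point $s'$ of the segment from $s$ to $s+y$ has $|s'_e-\bar s_e|\le3\epsilon\bar s_e$. As $\bar s_e\le n$, this gives $0<s'_e\le2n$. It also gives $1-6\epsilon\le\omega(s'_e)/\omega(\bar s_e)\le1+7\epsilon$, and hence $|\omega(s'_e)-g_e|\le8\epsilon u_e$. Integrating along the segment, the barrier changes by at most
\[
-\langle g,y\rangle+8\epsilon\|y\|\le-\kappa\epsilon+8\epsilon^2\le-\kappa\epsilon/2.
\]
Every term of $\Psi$ is at least $1/s_e>0$. So discarding an edge decreases $\Psi$, every slack is at least $1/\Psi_0$, and at most $2\Psi_0/(\kappa\epsilon)$ iterations perform a push.
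\end{proof}

In particular, the capacities can indeed be chosen short.

\begin{lemma}
The algorithm outputs a minimum ratio cycle.
\end{lemma}

\begin{proof}
Let $C^*$ be an optimal cycle, and suppose that its edges are still live. A vector pushed in Step~\ref{st:cut} is a tension and sums to zero on $C^*$. By (D1), the total vector pushed in Step~\ref{st:push} sums on $C^*$ to a positive multiple of
\[
c(C^*)-\lambda't(C^*)=(\lambda^*-\lambda')\,t(C^*),
\]
which is nonpositive by Lemma~\ref{lem:lambda}. The slacks on $C^*$ therefore sum to at most $|C^*|\le n$. They are positive, so none exceeds $n$, and no edge of $C^*$ is ever discarded.

When the algorithm stops, (D1) gives $0\in Y_N(\lambda')$. Thus $c-\lambda't$ is a tension on the live edges, and every live cycle has ratio $\lambda'$. One of these cycles is $C^*$.
\end{proof}

\subsubsection{Running Time}

There are $m^{1+o(1)}$ iterations by Lemma~\ref{lem:barrier}. We keep the numbers $|\langle g,f\rangle|$ in a heap. Step~\ref{st:lambda} takes constant time, because $L$ has at most two breakpoints. The pushes of an iteration have $\sum|\xi|=\epsilon$, and each deletion in Step~\ref{st:refresh} accounts for releases with $\sum u_e|\delta|\ge\epsilon$. By (D3) there are thus no more deletions than iterations. Theorem~\ref{thm:ds} bounds the total time by $m^{1+1/d+o(1)}$.

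The construction is uniform in $d$. Interleaving the algorithms for $d=1,2,\dots$, where the $d$-th receives a $2^{-d}$ share of the steps, gives a single algorithm with running time $m^{1+o(1)}$. We check in Section~\ref{sec:recursion} that all numbers have polynomial size on rational inputs. This proves Theorem~\ref{thm:main}. Taking $t=1$ gives the following.

\begin{corollary}\label{cor:mean}
In a directed graph with real weights, a minimum mean cycle, and hence a negative cycle if there is one, can be found deterministically in strongly polynomial time $m^{1+o(1)}$.
\end{corollary}

\section{Potentials That Are Robust to Deletions}\label{sec:fit}

In this section the network is static and capacities play no role. Let
\[
\mu_k(\lambda)=\min_{y\in Y_N(\lambda)}\ \min_{|D|\le k}\ \max_{e\notin D}|y_e|,
\]
where $D$ ranges over edge sets and an empty maximum is zero. A \emph{$Q$-fit} for $k$ consists of an edge set $A$ and an affine function $\pi(v)$ for every vertex $v$ such that
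\[
|(z+\nabla\pi)_e(\lambda)|\le Q\mu_k(\lambda)\qquad\text{for all $e\notin A$ and all $\lambda\in\R$.}
\]
The same $A$ and $\pi$ must work for all $\lambda$, although the best $y$ and $D$ depend on $\lambda$.

\begin{theorem}\label{thm:fit}
Given a network with $M\le m^{O(1)}$ edges and an integer $k\ge0$, we can compute a $2^{O(\log^2m)}$-fit with $|A|\le k\,m^{o(1)}$ in time $Mm^{o(1)}$.
\end{theorem}

\subsection{Removing Large Affine Functions}

\begin{lemma}\label{lem:peel}
Given a list of affine functions and an integer $k\ge0$, we can remove at most $3k+2$ of them in near-linear time so that the following holds for all $\lambda$ and all $\mu\ge0$. If all but $k$ functions $f$ of the original list satisfy $|f(\lambda)|\le\mu$, then every remaining function satisfies $|f(\lambda)|\le3\mu$.
\end{lemma}

\begin{proof}
We may assume that the list has more than $3k+2$ functions. Remove the $2k+1$ steepest ones, and let $\beta$ be their least absolute slope. Let $\lambda_0$ be the median of their roots, or $0$ if $\beta=0$. Then remove the $k+1$ remaining functions with the largest $|f(\lambda_0)|$.

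At least $k+1$ functions of the first group have $|f(\lambda)|\ge\beta|\lambda-\lambda_0|$, so $\beta|\lambda-\lambda_0|\le\mu$. Hence $|f(\lambda)-f(\lambda_0)|\le\mu$ for every $f$ outside the first group. Some function of the second group has $|f(\lambda)|\le\mu$, and thus $|f(\lambda_0)|\le2\mu$. Every remaining function therefore has $|f(\lambda_0)|\le2\mu$ and $|f(\lambda)|\le3\mu$.
\end{proof}

\subsection{Fitting Most of the Edges}

The next lemma embeds a hypercube into each expander and tests the weights of its squares. The decoding step is the cone argument known from coboundary expansion (see~\cite{Gro10}).

\begin{lemma}\label{lem:half}
For $k\ge1$, an $m^{o(1)}$-fit with $|A|\le M/4+k\,m^{o(1)}$ can be computed in time $Mm^{o(1)}$.
\end{lemma}

\begin{proof}
We call the vertices and edges of a hypercube \emph{corners} and \emph{links}. The algorithm is as follows.
\begin{enumerate}
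\item Apply Theorem~\ref{thm:decomp} with the degrees as demands. Put the at most $M/4$ edges between parts into $A$. From now on, degrees are measured inside the parts, and parts without edges are ignored.
\item For a part with degree sum $W$, take a cube $\{0,1\}^\ell$ with $2W\le2^\ell<4W$. Give each vertex $v$ a \emph{block} of $2^j$ corners that agree outside the first $j$ coordinates, where $j=\lceil\log_2\deg(v)\rceil$. Disjoint blocks can be allotted in order of decreasing size. Map each block to its vertex, and map the unused corners so that each $v$ receives at most $4\deg(v)$ of them.
\item Use Lemma~\ref{lem:routing} to map each link to a path between the images of its ends, taking the empty path if these coincide. This gives a weight to every walk in the cube.
\item Give each of the $\deg(v)$ edge ends at $v$ its own corner in the block of $v$. For each edge $e$ of the part, connect its two corners by a cube walk $R_e$ of length at most $2\ell$, so that every link is used $O(1)$ times. Bene\v{s} routing~\cite{Ben65} does this in time $O(\ell2^\ell)$.
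\item Form one closed \emph{test walk} in $N$ from every square of every cube, and one from every edge $e$ inside a part together with $R_e$. Every test walk has length at most $\Lambda=m^{o(1)}$, and every edge of $N$ lies on at most $K=m^{o(1)}$ of them. Apply Lemma~\ref{lem:peel} with parameter $kK$ to the weights of all test walks. Call the removed ones \emph{bad} and the others \emph{good}.
\end{enumerate}
Fix $\lambda$, and let $y$ and $D$ attain $\mu_k(\lambda)$. A closed walk has the same weight under $z(\lambda)$ as under $y$, and all but $kK$ test walks avoid $D$. So the weight of every good test walk is at most $3\Lambda\mu_k(\lambda)$ in absolute value.

It remains to define $\pi$. Choose a corner $\rho$ in each cube, as specified below. The \emph{canonical path} of a corner $x$ leads to $\rho$ by correcting the coordinates $1,2,\dots,\ell$ in this order. Let $\pi(x)$ be its weight. The canonical paths from one block meet before they leave it, and links within a block have weight zero. So $\pi$ is constant on the block of $v$, and we let $\pi(v)$ be this value.

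Consider a link $xx'$ in direction $j$. Its reduced weight is the weight of the closed walk formed by the link and the two canonical paths. These paths run in parallel until they merge at coordinate $j$. The reduced weight is therefore a signed sum of weights of squares, one in directions $i,j$ for each $i<j$ with $x_i\ne\rho_i$. Call the link \emph{bad} if one of these squares is bad.

A given square in directions $i<j$ occurs in such a sum only if its first $i-1$ coordinates agree with those of $\rho$. In that case it occurs for $2^{i-1}$ links. On average over $\rho$ it thus occurs for one link. One pass over the binary tree of prefixes finds a $\rho$ with no more bad links than bad squares.

Add $e$ to $A$ if its test walk is bad or $R_e$ contains a bad link. This adds $O(kK)$ edges. The reduced weight of any edge outside $A$ is a signed sum of the weights of at most $1+2\ell^2$ good test walks, which proves the lemma.
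\end{proof}

\subsection{Shrinking the Exceptional Set}

\begin{proof}[Proof of Theorem~\ref{thm:fit}]
For $k=0$, let $A=\emptyset$ and choose $\pi$ so that the reduced weights vanish on a spanning forest. Every other reduced weight is the weight of a closed walk of length at most $M$. This is an $M$-fit.

For $k\ge1$, start with the $1$-fit given by $A=E(N)$ and $\pi=0$. We show how to turn a $Q$-fit $(A,\pi)$ with $Q\ge1$ and $A\neq\emptyset$ into an $m^{O(1)}Q$-fit whose exceptional set has size at most $|A|/2+k\,m^{o(1)}$. Doing so $O(\log m)$ times proves the theorem.

Let $\hat z=z+\nabla\pi$ and $H=N-A$. Apply Theorem~\ref{thm:decomp} to $H$, where $\dem(v)$ is the degree of $v$ in $A$. The set $B$ of edges of $H$ between parts has size at most $|A|/4$. Let $\bar N$ be the network that has one vertex per part and the edges of $A$, with weights $\hat z$. Denote its functions $\mu$ by $\bar\mu$. We claim that
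\begin{equation}\label{eq:contract}
\bar\mu_{k'}(\lambda)\le m^{O(1)}Q\,\mu_k(\lambda)\qquad\text{for }k'=k+\lceil2k/\phi\rceil.
\end{equation}

To see this, let $\hat z(\lambda)+\nabla p$ and $D$ attain $\mu=\mu_k(\lambda)$. Then $|\nabla p|\le(Q+1)\mu$ on $H-D$. In each part $X$, let $X_0$ be a component of $H[X]-D$ of largest demand, and let $\bar p(X)$ be the value of $p$ at some vertex of $X_0$. On $X_0$, the potential $p$ differs from $\bar p(X)$ by at most $M(Q+1)\mu$.

Every other component $S$ satisfies $\dem(S)\le|E_H(S,X\setminus S)|/\phi$, and the edges counted here belong to $D$. Over all parts, these components thus have total demand at most $2k/\phi$. So all but $k'$ edges of $A$ lie outside $D$ and have both ends in the sets $X_0$. These edges satisfy $|\hat z(\lambda)+\nabla\bar p|\le\mu+2M(Q+1)\mu$, which proves~\eqref{eq:contract}.

Now apply Lemma~\ref{lem:half} to $\bar N$ and $k'$, obtaining $(\bar A,\bar\pi)$. Add $\bar\pi(X)$ to $\pi(v)$ for all $v\in X$, and replace $A$ by $\bar A\cup B$. The reduced weights on $H-B$ do not change, and those on $A\setminus\bar A$ are bounded as required by~\eqref{eq:contract}. Finally, $|\bar A\cup B|\le|A|/2+k\,m^{o(1)}$.
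\end{proof}

\section{Constructing the Data Structure}\label{sec:ds}

We reduce a dynamic network to a smaller one and apply this reduction $d$ times. Until Section~\ref{sec:recursion}, let $N$ be an initially empty network with at most $M=m^{\Theta(1)}$ edges that undergoes at most $U$ updates, where $M\le U\le m^{O(1)}$. By reusing the names of isolated vertices, we may assume a fixed vertex set $V$ of size $2M$.

Fix an integer $0\le k<M$. A new \emph{epoch} starts at the beginning and right after every $(k+1)$-th update. At its start we compute a fit $(A,\pi)$ by Theorem~\ref{thm:fit}. Edges inserted during the epoch join $A$. Thus $|A|\le k\,m^{o(1)}$ at all times, and $H=N-A$ only loses edges within an epoch.

\subsection{Improving the Fit}

We first reduce the quasipolynomial error of the fit to a constant. The determinant argument is the one used for barycentric spanners~\cite{AK08}.

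\begin{lemma}\label{lem:improve}
In time $Mm^{o(1)}$ per epoch we can maintain $\pi$, affine functions $\zeta_1,\zeta_2$, and vectors $r_1,r_2\in\R^{E(H)}$ of norm at most $1$ such that
\begin{gather}
z+\nabla\pi=\zeta_1r_1+\zeta_2r_2\quad\text{on }H,\label{eq:rep}\\
|\zeta_1(\lambda)|+|\zeta_2(\lambda)|\le64\,\nu_N(\lambda)\quad\text{for all }\lambda.\label{eq:small}
\end{gather}
Apart from losing the entries of deleted edges, these objects change $O(\log^2m)$ times per epoch.
\end{lemma}

\begin{proof}
Among the reduced weights on $H$, let $f_1$ be the steepest. Each reduced weight is a constant plus a multiple of $f_1$ with coefficient in $[-1,1]$. Let $f_2$ be the reduced weight whose constant is largest in absolute value. (If $H$ has no edges, let $f_1=f_2=0$.) Then each reduced weight on $H$ is a combination of $f_1$ and $f_2$ with coefficients in $[-2,2]$. Letting $\zeta_j$ be $f_j$ times a large enough power of two of size $m^{O(1)}$, we obtain~\eqref{eq:rep} with $\|r_j\|\le1/2$.

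At most $k$ edges are deleted during the epoch. Hence $\nu_N(\lambda)\ge m^{-O(1)}\mu_k(\lambda)$ throughout, where $\mu_k$ refers to the network at the start. So for a power of two $Q=2^{O(\log^2m)}$, $Q\ge2$, the initial functions satisfy $|\zeta_1|+|\zeta_2|\le Q\nu_N$ during the whole epoch.

Let $H^+$ be $H$ with two auxiliary loops $o_1,o_2$ of capacity $1$, whose weights are the initial functions $\zeta_1/Q$ and $\zeta_2/Q$. Then $\nu_{H^+}\le2\nu_N$ at all times. Set $r_j(o_j)=1/Q$ and $r_j(o_{3-j})=0$. We maintain~\eqref{eq:rep} and $\|r_j\|\le1$ on $H^+$. Define the seminorm
\[
\Phi(a_1,a_2)=\min_p\|a_1r_1+a_2r_2+\nabla p\|_{H^+},
\]
so that $\nu_{H^+}(\lambda)=\Phi(\zeta_1(\lambda),\zeta_2(\lambda))$.

For every multiple $\theta$ of $1/16$ in $[-1,1]$, run monitors from Theorem~\ref{thm:regression}(b) for $\Phi(1,\theta)$ and $\Phi(\theta,1)$. This is possible because $|r_j(e)|\le1/u_e\le m^{O(1)}$. Suppose that the monitor for $\Phi(1,\theta)$ raises an alarm; the other case is symmetric. By Theorem~\ref{thm:regression}(a) we find $p$ with $\|r_1+\theta r_2+\nabla p\|\le1/2$. We then perform the simultaneous \emph{exchange}
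\[
r_1\leftarrow2(r_1+\theta r_2+\nabla p),\qquad\pi\leftarrow\pi+\zeta_1p,\qquad\zeta_1\leftarrow\zeta_1/2,\qquad\zeta_2\leftarrow\zeta_2-\theta\zeta_1,
\]
and restart all monitors. An exchange preserves~\eqref{eq:rep} and $\|r_j\|\le1$. Tensions vanish on loops, so it doubles the determinant of the $2\times2$ matrix $(r_j(o_i))$. This determinant starts at $Q^{-2}$. It never exceeds $1$, since both columns have $\ell_1$-norm at most $1$. Hence there are at most $2\log_2Q$ exchanges.

If no monitor raises an alarm, the triangle inequality gives $\Phi(a)\ge1/8-1/16$ whenever $\max\{|a_1|,|a_2|\}=1$. Therefore $|\zeta_1|+|\zeta_2|\le32\nu_{H^+}\le64\nu_N$.
\end{proof}

\subsection{Reducing the Network}

We maintain the tree $T$ of Lemma~\ref{lem:tree} for $H$, using one instance across all epochs. We define a network $N'$ on the nodes of $T$ and a set $\cC$ of \emph{free cuts}. Every $a\in E(N')\cup\cC$ has a capacity $u_a$, an \emph{image} $J_a\in\R^{E(N)}$, and the gradient $g_a=\langle g,J_a\rangle$.
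\begin{itemize}
\item Every $e\in A$ is an edge of $N'$, with capacity $u_e$ and weight $(z+\nabla\pi)_e$. Its image is the unit vector of $e$.
\item For $j=1,2$, the network $N'$ has a loop with capacity $1$ and weight $\zeta_j$. Its image is $r_j$ on $H$ and zero on $A$.
\item Every tree edge $x$ with $u_x>0$ keeps its capacity. Its image is $\nabla\mathbf 1_{S_x}$ on $H$ and zero on $A$. If $S_x$ contains an end of an edge of $A$, then $x$ is an edge of $N'$ with weight zero. Otherwise $x\in\cC$.
\end{itemize}
Tree edges of capacity zero are omitted; by (T1) their images would be zero. The network $N'$ has at most $2+(2h+1)|A|\le2+k\,m^{o(1)}$ edges. For $k=0$ it has only the two loops. We write $Jy'=\sum_{a\in E(N')}y'_aJ_a$.

\subsubsection{Correctness}

\begin{lemma}\label{lem:reduce}
The following hold for every $\lambda$.
\begin{enumerate}
\item[(R1)] $\|J_a\|\le u_a$ for all $a$, and every edge of $N$ lies in the support of at most $2h+2$ images. The images of free cuts are tensions.
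\item[(R2)] $J$ maps $Y_{N'}(\lambda)$ into $Y_N(\lambda)$, and hence tensions to tensions.
\item[(R3)] Every $y\in Y_N(\lambda)$ equals $Jy'+\sum_{a\in\cC}\gamma_aJ_a$ for some $y'\in Y_{N'}(\lambda)$ and coefficients with $\|y'\|+\sum_{a\in\cC}u_a|\gamma_a|\le m^{o(1)}\|y\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm bound follows from (T1) and $\|r_j\|\le1$. An edge of $H$ occurs only in the images of the two loops and of the edges on the tree path between its ends. For a free cut $x$, the tension $\nabla\mathbf 1_{S_x}$ vanishes on $A$, so it equals $J_x$. This proves (R1).

Let $\bar p$ be a potential on $V(T)$ with restriction $p$ to $V$. Then
\begin{equation}\label{eq:identity}
J\big(z'(\lambda)+\nabla\bar p\big)+\sum_{a\in\cC}\nabla\bar p(a)\,J_a=z(\lambda)+\nabla\big(\pi(\lambda)+p\big),
\end{equation}
where $z'$ denotes the weights of $N'$. On $A$ this holds by definition. On $H$ it follows from~\eqref{eq:rep}, because $\sum_x\nabla\bar p(x)\mathbf 1_{S_x}$, summed over all tree edges, differs from $p$ by a constant. With (R1), this identity gives (R2).

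For (R3), write $y=z(\lambda)+\nabla(\pi(\lambda)+p)$. By~\eqref{eq:rep} and~\eqref{eq:small},
\[
\|\nabla p\|_H\le\|y\|+|\zeta_1(\lambda)|+|\zeta_2(\lambda)|\le65\|y\|.
\]
Extend $p$ by (T2) and apply~\eqref{eq:identity}. The edges of $A$ contribute at most $\|y\|$, the loops at most $64\|y\|$, and the tree edges $\|\nabla\bar p\|_T\le m^{o(1)}\|y\|$.
\end{proof}

\subsubsection{Running Time}

\begin{lemma}\label{lem:maintain}
We can maintain $N'$ and $\cC$ in time $Um^{o(1)}M/(k+1)$, with $Um^{o(1)}$ insertions and deletions. While an element is present, its data and its image do not change, and all edges in the support of its image are present in $N$.
\end{lemma}

\begin{proof}
There are $O(U/(k+1))$ epochs. Theorem~\ref{thm:fit} and Lemma~\ref{lem:improve} take time $Mm^{o(1)}$ for each. At the start of an epoch, only the edges of the old and the new set $A$ move into or out of $H$. So $H$, and with it $T$, undergoes $Um^{o(1)}$ changes in total. We replace the copies of the edges of $A$ in $N'$ at every start of an epoch and at every exchange, and we replace the two loops at every update. This also amounts to $Um^{o(1)}$ changes.

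For each update, consider the ends of all edges that enter or leave $H$ or $A$ and of all changed tree edges. We \emph{mark} these nodes and all their ancestors, in both the old and the new tree. An unmarked node $x$ keeps its parent, subtree, capacity, and image, and it does not move between $N'$ and $\cC$. So it suffices to replace the tree edges of marked nodes. There are $Um^{o(1)}$ marks in total.

The gradient $g_x$ is the sum, over $v\in S_x$, of the gradients of the edges of $H$ entering $v$ minus those leaving $v$. The number of ends of edges of $A$ in $S_x$ is a subtree sum as well. Such sums can be updated in time proportional to the number of marked nodes.
\end{proof}

\subsection{Passing on Pushes}

For $a\in E(N')\cup\cC$, a \emph{push of $\xi$ on $a$} adds $\xi J_a$ to a backlog $b\in\R^{E(N)}$. Its \emph{mass} is $u_a|\xi|$. To \emph{release} $e$ means to output $(e,b_e)$ and reset $b_e$ to zero, which has mass $u_e|b_e|$. By (R1) and the triangle inequality, the released mass never exceeds the pushed mass. We release every edge before it is deleted.

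We must also detect edges with a large backlog. A similar task is solved in~\cite{BCK24} with the internal structure of the sparsifier. The proof below uses only (T1) and (T2).

\begin{lemma}\label{lem:push}
Let $\eta=m^{-o(1)}$. We can ensure that $u_e|b_e|\le\eta$ for all $e$ after every push. For $P\le m^{O(1)}$ pushes of total mass $\Xi\le m^{O(1)}$, this takes time $m^{o(1)}\big(P+\Xi+UM/(k+1)\big)$.
\end{lemma}

\begin{proof}
A push on an edge of $A$ is released at once, so consider the other pushes. A \emph{phase} is a maximal period without a new epoch or an exchange. At its end we release all edges, which is within the time bound. During a phase, $r_1$ and $r_2$ are fixed and $H$ only loses edges.

Number the pushes of the phase. An interval $I$ of them, of total mass $\Xi_I$, has on $H$ the effect
\[
\xi_{I,1}r_1+\xi_{I,2}r_2+\nabla p_I .
\]
Here $\xi_{I,j}$ is the sum pushed on loop $j$, and $p_I$ is the sum of $\xi\mathbf 1_{S_x}$ over the pushes on tree edges $x$, with $S_x$ taken at the time of the push. We have $|\xi_{I,j}|\le\Xi_I$ and $\|\nabla p_I\|_H\le\Xi_I$.

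Whenever a dyadic interval $I$ ends, we release a superset of the edges $e$ on which one of these three terms is at least $\eta'/u_e$ in absolute value. The pushes since the last release of an edge split into $O(\log m)$ completed dyadic intervals, none of which caused its release. So a suitable $\eta'=\eta/O(\log m)$ ensures $u_e|b_e|\le\eta$. For the first two terms, the edges in question form a prefix, of length at most $\Xi_I/\eta'$, of a list sorted by $u_e|r_j(e)|$. It remains to handle $\nabla p_I$.

\emph{Storing $p_I$.} We give every tree node a value, equal to $p_I$ on $V$, and store the differences along tree edges. A push on $x$ changes one difference, and it marks $x$ and its ancestors. When the tree changes, old nodes keep their values and new nodes get the value zero. This changes only the differences of marked nodes. We keep one such copy for each interval length, and one for the whole phase. From the latter and the amounts already released, any $b_e$ can be computed in time $O(h)$.

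Let $Z$ be the set of current nodes that have been marked, by pushes or updates, since the previous interval of the same length as $I$ ended, or since the phase began. It is closed under taking ancestors, and every non-root node outside $Z$ has the value of its parent.

\emph{Choosing better values at tree nodes.} The stored values may have large differences on tree edges, so we optimize them. For every $x\in Z$ create a twin $x'$, which takes over the edges from $x$ to its parent and to its children in $Z$. Make $x$ a child of $x'$, and call the resulting tree $\tilde T$. The stored value is constant on the subtree of $x$ in $\tilde T$.

Let the capacity $\beta_x$ of the edge $(x',x)$ be that of a minimum cut, within this subtree, between $x$ and the vertices of $V$. If $x\in V$, let $\beta_x$ be the total capacity of $H$. Then (T1) holds for $\tilde T$, because an edge of $H$ that leaves the subtree also crosses one of the tree edges of the minimum cut. The minimum cut below a node $x\notin V$ is the sum, over its children $x_1$, of the smaller of $u_{x_1}$ and the minimum cut below $x_1$ (infinite if $x_1\in V$). We maintain these sums in $T$ by updating them at marked nodes. Subtracting the terms of children in $Z$ gives all $\beta_x$ in time $O(|Z|)$.

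Let $\bar p$ extend $p_I$ as in (T2). By considering level sets, $\bar p$ costs at least $\beta_x|\bar p(x)-p_I(x)|$ within the subtree of $x$ in $\tilde T$, where $p_I(x)$ is the stored value. So if each twin $x'$ gets the value $\bar p(x)$ and all other nodes keep their stored values, the cost on $\tilde T$ is at most $\|\nabla\bar p\|_T\le m^{o(1)}\Xi_I$. Optimizing the values of the twins is an instance of Theorem~\ref{thm:regression}(a) with $O(|Z|)$ edges, in which all other nodes are merged into one. In time $|Z|m^{o(1)}$ we thus obtain a potential $q$ on $\tilde T$ that agrees with $p_I$ on $V$, has $O(|Z|)$ nonzero differences, and satisfies
\[
\|\nabla q\|_{\tilde T}\le m^{o(1)}\Xi_I+1.
\]

\emph{Listing the edges.} If $u_e|\nabla p_I(e)|\ge\eta'$, then some edge $a$ on the path in $\tilde T$ between the ends of $e$ satisfies
\begin{equation}\label{eq:heavy}
u_e\,|\nabla q(a)|\ge\eta'/(2h+2).
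\end{equation}
By (T1), at most $(2h+2)u_a|\nabla q(a)|/\eta'$ edges $e$ cross the cut of $a$ and satisfy~\eqref{eq:heavy}. Over all $a$, this is at most $m^{o(1)}(\Xi_I+1)$ edges, and we release all of them.

To list them, we keep $T\cup H$ in a dynamic maximum spanning forest structure with polylogarithmic amortized update time~\cite{HLT01}. Edges of $H$ are weighted by capacity, and tree edges have infinite weight. We turn $T$ into $\tilde T$ with $O(|Z|)$ updates. If we delete $a$, then its replacement is a crossing edge of largest capacity. We report and delete replacements as long as they satisfy~\eqref{eq:heavy}, and then undo the deletions. After doing this for all $a$ with $\nabla q(a)\ne0$, we restore $T$.

The interval $I$ thus costs $m^{o(1)}(|Z|+\Xi_I+1)$. Every push and every mark is counted for $O(\log m)$ intervals, which gives the claimed bound.
\end{proof}

\subsection{The Recursion}\label{sec:recursion}

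\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Let $N_0=N$. For $0\le i<d$, let $N_{i+1}$ and $\cC_i$ be obtained from $N_i$ by the reduction with
\[
k_i=\lceil m^{1-(i+1)/d}\rceil-1.
\]
Then $N_i$ has at most $M_i=m^{1-i/d+o(1)}$ edges. As $k_{d-1}=0$, the network $N_d$ consists of two loops of capacity $1$.

Let $J^{(i)}\colon\R^{E(N_i)}\to\R^{E(N)}$ be the composition of the maps $J$. It does not increase norms, and it preserves inner products with the gradients. Let $\zeta_1,\zeta_2$ be the weights of the two loops of $N_d$, and let $y_1,y_2$ be the images of their unit vectors under $J^{(d)}$. Let
\[
\cF=\{J^{(i)}J_a/u_a \mid 0\le i<d,\ a\in\cC_i\}.
\]
By (R1) and (R2), the members of $\cF$ are tensions, and all these vectors have norm at most $1$. Their inner products with $g$ are the known numbers $g_a/u_a$. The only element of $Y_{N_d}(\lambda)$ is $(\zeta_1(\lambda),\zeta_2(\lambda))$. So $d$ applications of (R2) give (D1), and $d$ applications of (R3) give (D2) with $\alpha=m^{o(1)}$.

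Each level $i<d$ keeps a backlog $b_i\in\R^{E(N_i)}$ by Lemma~\ref{lem:push}. A push of $\xi y$ by the user becomes a push of mass $|\xi|$ on the corresponding free cut or loop. A release at level $i+1$ is passed to level $i$ as a push, and releases at level $0$ are output.

An update of $N_i$ is processed in three stages. First, we determine which elements of $N_{i+1}$ and $\cC_i$ have to be replaced, and delete them recursively. The pushes that this causes are served in the old state of level $i$. Second, we release the deleted edge, or all edges if the phase ends, and switch to the new state. Third, we insert the new elements recursively. Every push therefore refers to a valid image, and no edge disappears with a nonzero backlog. Since images do not change (Lemma~\ref{lem:maintain}), the backlog of the user is always
\[
b=\sum_{i<d}J^{(i)}b_i.
\]
When an edge $e$ of $N$ is released for deletion, all elements whose images involve $e$ are already gone, so all of $b_e$ is released. By (R1), the map $J$ increases $\max_eu_e|y_e|$ by a factor of at most $2h+2$. Choosing $\eta=\epsilon/(d(2h+2)^d)$ thus gives $u_e|b_e|\le\epsilon$. No level releases more mass than it receives. This proves (D3).

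By Lemma~\ref{lem:maintain}, every level sees $m^{1+o(1)}$ updates; note that pushes cause no updates. Every level receives mass at most $m^{1+o(1)}$, and $M_i/(k_i+1)\le m^{1/d+o(1)}$. If level $i$ receives $P_i$ pushes, it therefore takes time $m^{1+1/d+o(1)}+m^{o(1)}P_i$. Here $P_i$ is at most the number of pushes by the user plus the time spent at level $i+1$. As $d$ is constant, the total time is $m^{1+1/d+o(1)}$.
\end{proof}

\subparagraph{Size of the numbers.}
Suppose that the input is rational. Theorem~\ref{thm:fit} forms $\pi$ from sums along walks, and Lemma~\ref{lem:improve} combines weights with short coefficients $O(\log^2m)$ times per epoch. Each epoch starts afresh from the weights of its own network. So all weights at all levels are linear combinations of the input weights with dyadic coefficients of polylogarithmic length.

The initial entries of $r_1,r_2$ are quotients of determinants of order at most two in these weights, and exchanges combine them with short numbers. The gradients at level $0$ are short, and those at level $i+1$ are inner products of the gradients at level $i$ with images. The amounts pushed by the algorithm of Section~\ref{sec:main} arise from the current weights and gradients by $O(1)$ operations. All these numbers have polynomial size. Backlogs and slacks are polynomially bounded sums of products of pushed amounts with entries of images, and the product of the polynomially many denominators involved is a common denominator. They influence the rest of the computation only through comparisons and rounding. Hence the algorithm is strongly polynomial.

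\section{Conclusion}

The minimum ratio cycle problem, and with it the minimum mean cycle problem, can be solved deterministically in almost-linear strongly polynomial time. The subpolynomial factor comes from the recursion and from the expander and flow subroutines, and we make no claim of practicality. It remains open whether time $\tilde O(m)$ is possible. Our algorithm also multiplies and divides input numbers and does not compute distances, so it does not replace the shortest path algorithm of~\cite{HLLZ26a}. It would be interesting to match Corollary~\ref{cor:mean} for negative cycles with additions, subtractions, and comparisons alone.

\end{document}
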